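\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Sharp spectral gap and logarithmic Sobolev constant for the small noise Allen--Cahn system\\ in dimensions one, two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
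\maketitle

\begin{abstract}
We consider the lattice approximation of the stochastic Allen--Cahn equation on a small torus of dimension $d\le3$, renormalised when $d\ge2$. We prove that its spectral gap obeys an Eyring--Kramers formula, with a relative error of the order of the temperature, uniformly in the number of sites. We also prove that below a temperature which does not depend on the number of sites, the logarithmic Sobolev constant is exactly equal to the spectral gap. The asymptotics of both constants carry over to the continuum $\Phi^4_d$ measures.
\end{abstract}

\section{Introduction}

Fix $\mu>1$ and $d\in\{1,2,3\}$. For $N\ge2$ let $\Lambda=(N^{-1}\mathbb Z/\mathbb Z)^d$ be the grid with $N^d$ sites in the unit torus $\mathbb T^d$. We study the relaxation to equilibrium, at small temperature $h>0$, of the system
\begin{equation}\label{sde}
d\xi(x)=\big[-(K\xi)(x)+(1+a)\xi(x)-\xi(x)^3\big]dt+\sqrt{2hN^d}\,dB_x,\qquad x\in\Lambda .
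\end{equation}
The $B_x$ are independent Brownian motions and
\[
(K\xi)(x)=\frac{\mu}{4\sin^2(\pi/N)}\sum_{i=1}^d\big(2\xi(x)-\xi(x+e_i/N)-\xi(x-e_i/N)\big).
\]
For $v\in\R^\Lambda$ we write $\int v=\bar v=N^{-d}\sum_xv(x)$. The scalar product $\lp\cdot,\cdot\rp$, the norms $\|\cdot\|_p$ and $\|\cdot\|=\|\cdot\|_2$, convolutions and the gradient $\nabla$ all refer to this normalised measure. Let $G_t(x)$ be the convolution kernel of $(K+t)^{-1}$. The constant $a$ is the usual mass counterterm,
\begin{equation}\label{counter}
a=3hc_1-6h^2c_2,\qquad |c_1-G_1(0)|+\Big|c_2-\int G_1(x)^3dx\Big|\le c_*,
\end{equation}
where $c_1,c_2$ depend on $N$ but not on $h$, and $c_*$ is fixed. For $d=1$ one may take $c_1=c_2=0$, and \eqref{sde} is then the system of Di Ges\`u and Le Peutrec \cite{DGLP}. For $d=2$ one may take $c_2=0$, while $c_1$ grows like $\log N$. For $d=3$, $c_1$ grows like $N$ and $c_2$ like $\log N$.

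\medskip\noindent{\bf Relaxation properties: background and previous results.}
The equilibrium measure of \eqref{sde} is
\[
m(d\xi)\propto e^{-V(\xi)/h}d\xi,\qquad V(\xi)=\frac12\lp\xi,K\xi\rp+\frac14\int(\xi^2-1)^2-\frac a2\int\xi^2,
\]
and its Dirichlet form is $\cE(f)=h\int\|\nabla f\|^2dm$. The spectral gap $\lambda(h,N)$ and the logarithmic Sobolev constant $\rho(h,N)$ are the largest constants such that, for all $f$,
\[
\lambda(h,N)\Var_m(f)\le\cE(f),\qquad \rho(h,N)\Ent_m(f^2)\le2\,\cE(f).
\]
One always has $\rho\le\lambda$. The nonnegative operator associated with $\cE$ has discrete spectrum $0<\lambda\le\lambda_2\le\dots$, counted with multiplicity.

When $a=0$, the energy has two minima $\pm1$, separated by the saddle $0$ at height $1/4$. The Eyring--Kramers formula then predicts $\lambda\approx p(N)e^{-1/4h}$, where for general $c_1$
\begin{equation}\label{prefactor}
p(N)=\frac1\pi\left|\frac{\det(K+2)}{\det(K-1)}\right|^{1/2}e^{-\frac32c_1}.
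\end{equation}
For fixed $N$ this asymptotics is known for $\lambda$ \cite{BGK,HKN} and for $\rho$ \cite{MS}. The difficulty is uniformity in $N$. For $d=1$ and $a=0$, the main theorem of \cite{DGLP} states that, uniformly in $N$,
\begin{equation}\label{old}
C_\delta\,e^{-\frac{3+2\sqrt2+\delta}{24h}}e^{-\frac1{4h}}\le\rho(h,N)\le\lambda(h,N)\le p(N)e^{-\frac1{4h}}(1+O(h)).
\end{equation}
The same paper shows that the upper bound on $\lambda$ is sharp when $N\le Ch^{-\alpha}$ with $\alpha<3/4$. Brooks and Di Ges\`u \cite{BrDG1} removed this restriction on $N$. In \cite{BrDG2} they extended the formula for $\lambda$ to Gibbs measures which are regular perturbations of a Gaussian measure. This covers the Allen--Cahn equation on longer intervals and the Cahn--Hilliard equation, but not renormalised models. The results of \cite{BrDG1,BrDG2} concern eigenvalues, and leave the lower bound on $\rho$ in \eqref{old} unchanged.

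For $d=2$, an Eyring--Kramers law for mean transition times is proved in \cite{BDW,TW}. For $d=2,3$, large deviations for the dynamics are proved in \cite{HW}. In these dimensions Barashkov and Laarne \cite{BaLa}, in their study of the hyperbolic model, computed the equilibrium weight of the transition state. Static information of this kind leads to upper bounds on $\lambda$, but not to lower bounds. Finally, Bauerschmidt and Dagallier \cite{BD} proved $\inf_N\rho(h,N)>0$ for each fixed $h$, without sharp dependence on $h$.

\medskip\noindent{\bf Statement of the main results.}
In the following theorems, $h_0,c,C$ are positive constants which depend only on $\mu$ and $c_*$.

\begin{theorem}\label{th.gap}
Let $d\le3$. For all $h\in(0,h_0]$ and $N\ge2$,
\[
\lambda(h,N)=p(N)\,e^{-\frac1{4h}}\big(1+\epsilon(h,N)\big),\qquad|\epsilon(h,N)|\le Ch .
\]
Moreover $C^{-1}\le p(N)\le C$.
\end{theorem}

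\begin{theorem}\label{th.lsi}
Let $d\le3$. For all $h\in(0,h_0]$ and $N\ge2$,
\[
\rho(h,N)=\lambda(h,N).
\]
\end{theorem}

\begin{theorem}\label{th.second}
Let $d\le3$. For all $h\in(0,h_0]$ and $N\ge2$ we have $\lambda_2(h,N)\ge c$, and every even function $f$ satisfies $\Ent_m(f^2)\le Ch^{-1}\cE(f)$.
\end{theorem}

Thus the last three members of \eqref{old} agree up to a factor $1+O(h)$, and this remains true in dimensions two and three. To our knowledge, Theorem~\ref{th.gap} is new for $d=2,3$, and for $d=3$ it is the first Eyring--Kramers formula for the dynamics \eqref{sde} that is uniform in $N$. Theorem~\ref{th.lsi} appears to be new in every dimension. We do not treat $\mu\le1$, nor mean transition times.

To pass to the continuum, identify $\xi\in\R^\Lambda$ with a step function on $\mathbb T^d$.

\begin{corollary}\label{cor}
Let $c_1=G_1(0)$ and $h\le h_0$. The measures $m$ are tight in $H^{-2}(\mathbb T^d)$ as $N\to\infty$. For every limit point, the Poincar\'e and logarithmic Sobolev constants, defined with the $L^2(\mathbb T^d)$ gradient on smooth bounded cylinder functions, are both of the form
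\[
\frac1\pi\prod_{k\in\mathbb Z^d}\left(\Big|\frac{\mu|k|^2+2}{\mu|k|^2-1}\Big|^{1/2}e^{-\frac3{2(\mu|k|^2+1)}}\right)e^{-\frac1{4h}}\,(1+O(h)).
\]
\end{corollary}

\noindent{\bf Comments on the techniques.}
The arguments of \cite{DGLP} rely on the convexity of $V$ in the directions orthogonal to the constants. The counterterm destroys this convexity when $d\ge2$. We recover a substitute for it at the level of covariances. As in \cite{BD}, the inputs are the correlation inequality of Ding, Song and Sun \cite{DSS} and the skeleton inequalities of Brydges, Fr\"ohlich and Sokal \cite{BFS}. In \cite{BD} they control the top eigenvalue of the covariance. By splitting a test vector into its positive and negative parts, we also control the covariance on non-constant directions. It follows that $m$, conditioned on a noisy observation of the spatial mean, satisfies a uniform logarithmic Sobolev inequality. This last step uses the decomposition of \cite{BB} and stochastic localisation \cite{CE,BBD}.

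We then compute the law of the observation. We use an approximate solution of the Polchinski equation and a backward equation for the remainder, a scheme due to Gubinelli and Meyer \cite{GM}. Here the covariance bounds supply all large field estimates in advance, so a second order expansion is enough even for $d=3$. The sharp lower bound on $\lambda$ follows by a two-scale argument in the spirit of \cite{GOVW,MS}. Theorem~\ref{th.lsi} follows from a general criterion for even measures, Proposition~\ref{pr.crit}, which exploits the fourth order deficit in the two-point logarithmic Sobolev inequality.

\medskip\noindent{\bf Plan of the paper.}
Section~\ref{s.basic} collects kernel estimates and correlation inequalities. Section~\ref{s.unif} contains the uniform bounds for the conditioned measures, and Section~\ref{s.mean} the law of the observed mean. Theorems~\ref{th.second}, \ref{th.gap} and \ref{th.lsi} are proved in Sections~\ref{s.second}, \ref{s.gap} and \ref{s.lsi} respectively.

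\section{Basic properties of the model}\label{s.basic}

\subsection{Notation and Gaussian estimates}

The constants $c,C$ and those implicit in $\lesssim$ and $O(\cdot)$ depend only on $\mu$, $c_*$ and the Lebesgue exponents involved. We assume $h\le h_0\le1$, and decrease $h_0$ finitely many times. Test functions are taken in $C_b^\infty(\R^\Lambda)$, which is a core for $\cE$.

Kernels are normalised by $(Av)(x)=\int A(x,y)v(y)dy$, and the kernel of the identity is $\delta=N^d\mathbf 1_{\{0\}}$. We identify a translation invariant operator with its convolution kernel, so that $A(0)=\Tr A$. Pointwise powers of a kernel are written $A^{\circ j}$, and we set
\[
\Theta[A]=A^{\circ3}-c_2\delta .
\]
Let $Pv=\bar v$ and $P^\perp=1-P$. The eigenvalues of $K$ are
\[
\nu_k=\mu\sum_{i=1}^d\frac{\sin^2(\pi k_i/N)}{\sin^2(\pi/N)},\qquad k\in\mathbb Z^d\cap(-N/2,N/2]^d .
\]
They satisfy $\nu_k\ge c|k|^2$, and $K\ge\mu P^\perp$. For $k\ne0$ we have $\log\frac{\nu_k+2}{\nu_k-1}-\frac3{\nu_k+1}=O(|k|^{-4})$, which is summable. Hence $p(N)$ is bounded above and below. When $c_1=G_1(0)$, dominated convergence shows that $p(N)$ tends to the prefactor in Corollary~\ref{cor}.

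\begin{lemma}\label{le.G}
For $t\ge1$,
\begin{align}
&\|G_t\|_p\lesssim t^{\frac12-\frac3{2p}}\quad(1\le p<3),\label{G1}\\
&|G_t(0)-c_1|\lesssim t^{1/2},\qquad\Big|\int\Theta[G_t]\Big|\lesssim\log2t,\label{G2}\\
&\|\Theta[G_t]*G_t\|_p\lesssim t^{\frac12-\frac3{2p}}\log2t\quad(p=1,2).\label{G3}
\end{align}
\end{lemma}

\begin{proof}
Write $G_t=\int_0^\infty e^{-t\theta}k_\theta\,d\theta$, where $k_\theta$ is the kernel of $e^{-\theta K}$. It is the probability density of a simple random walk, and satisfies the standard bounds
\[
\|k_\theta\|_\infty\lesssim1+\theta^{-3/2},\qquad\int|y|^2k_\theta(y)dy\lesssim\theta,\qquad\|k_\theta(\cdot-y)-k_\theta\|_1\lesssim\min(1,|y|\theta^{-1/2}).
\]
Here $|y|$ is the distance to $0$ in $\mathbb T^d$. The last bound follows from the unimodality of the walk on $\mathbb Z$, by taking products and periodising.

The first bound gives $\|k_\theta\|_p\lesssim1+\theta^{-\frac32(1-\frac1p)}$, and hence \eqref{G1}. Since $\partial_tG_t=-G_t*G_t$, we have $|\partial_tG_t(0)|=\|G_t\|^2\lesssim t^{-1/2}$ and $|\partial_t\int G_t^{\circ3}|\le3\|G_t\|^4\lesssim t^{-1}$. With \eqref{counter} this gives \eqref{G2}.

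For $p=1,2$, the semigroup property gives $\|k_\theta(\cdot-y)-k_\theta\|_p\lesssim|y|^{1/4}\theta^{-1/8}\|k_{\theta/2}\|_p$. Therefore
\[
\|G_t(\cdot-y)-G_t\|_p\lesssim|y|^{1/4}t^{1/8}\,t^{\frac12-\frac3{2p}} .
\]
Also $\||y|^{1/12}k_\theta\|_3\lesssim\theta^{1/24}(1+\theta^{-1})$, so that $\int|y|^{1/4}G_t(y)^3dy\lesssim t^{-1/8}$. Now \eqref{G3} follows from
\[
\Theta[G_t]*G_t=\int G_t(y)^3\big(G_t(\cdot-y)-G_t\big)dy+G_t\int\Theta[G_t].\qedhere
\]
\end{proof}

\subsection{Correlation inequalities}

From now on we use the variable $\vp=\xi/\sqrt h$, in which
\[
m(d\vp)\propto\exp\Big(-\frac12\lp\vp,(K-1-a)\vp\rp-\frac h4\int\vp^4\Big)d\vp,\qquad\cE(f)=\int\|\nabla f\|^2dm .
\]
For $s\ge0$ and $J\in\R^\Lambda$ define the operator $T_s$ and the probability measure $m_{s,J}$ by
\[
T_s=sP^\perp+\max(s,2)P,\qquad m_{s,J}(d\vp)\propto e^{-\frac12\lp\vp,T_s\vp\rp+\lp J,\vp\rp}m(d\vp).
\]
Let $\Sigma_{s,J}$ be the covariance operator of $m_{s,J}$. For $t\ge1$, $m_{t+1,J}$ is a ferromagnetic $\vp^4$ measure with quadratic part $K+t-a$ and external field $J$. We put $S_t=\Sigma_{t+1,0}$.

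We use two known inequalities. Both hold on every discrete torus and for every value of $a$.

\begin{proposition}\label{pr.known}
Let $t\ge1$.

{\rm(i) (\cite{DSS}; for $\vp^4$ measures see \cite[Section 2]{BD}.)} For all $J$ and all $x,y\in\Lambda$,
\[
0\le\Sigma_{t+1,J}(x,y)\le S_t(x-y).
\]

{\rm(ii) (\cite[(5.12)--(5.13)]{BFS}; see also \cite[Section 4]{BD}.)} Let $\Xi=(3hS_t(0)-a)\delta-6h^2S_t^{\circ3}$ and $Q(x)=S_t(x)\,(S_t^{\circ2}*S_t^{\circ2})(x)$. Then, pointwise,
\[
-54h^3\,G_t*Q*S_t\le S_t-G_t+G_t*\Xi*S_t\le0 .
\]
\end{proposition}

The next lemma is the continuity argument of \cite{BFS,BD}, with the dependence on $h$ and $t$ made explicit.

\begin{lemma}\label{le.S}
For all $t\ge1$ we have $t^{3/2}\|S_t-G_t\|_1+\|S_t-G_t\|_\infty\lesssim h$. In particular $\|S_t\|^2\lesssim t^{-1/2}$.
\end{lemma}

\begin{proof}
Call the left hand side $e(h)$, and suppose that $e(h)\le1$. By interpolation, $S_t$ then satisfies \eqref{G1}. We also get $|S_t(0)-c_1|\lesssim t^{1/2}$ and $\|S_t^{\circ3}-G_t^{\circ3}\|_1\lesssim t^{-1/2}$. The H\"older and Young inequalities give $\|Q\|_1\le\|S_t\|_{5/2}^5\lesssim t^{-1/2}$. Since
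\[
\Xi=3h(S_t(0)-c_1)\delta-6h^2\Theta[G_t]-6h^2(S_t^{\circ3}-G_t^{\circ3}),
\]
Lemma~\ref{le.G} yields $\|G_t*\Xi\|_p+h^3\|G_t*Q\|_p\lesssim ht^{1-\frac3{2p}}$ for $p=1,2$. Combine this with $\|S_t\|_1\lesssim t^{-1}$, $\|S_t\|_2\lesssim t^{-1/4}$ and Proposition~\ref{pr.known}(ii). We obtain $e(h)\le C_0h$, with $C_0$ independent of $N$ and $t$.

For fixed $N$ and $t$, the function $e$ is continuous and $e(0)=0$. So if $C_0h_0<1$, it cannot reach the value $1$ on $[0,h_0]$.
\end{proof}

\section{Uniform bounds in the number of sites}\label{s.unif}

\begin{theorem}\label{th.unif}
For all $s\ge0$, $J\in\R^\Lambda$ and $f$,
\begin{align}
\Sigma_{s,J}&\le\gamma_s:=(1+s)^{-1}+C(1+s)^{-3/2},\label{cov}\\
\Ent_{m_{s,J}}(f^2)&\lesssim(1+s)^{-1}\int\|\nabla f\|^2dm_{s,J}.\label{lsi}
\end{align}
\end{theorem}

We shall use two consequences. First, \eqref{lsi} implies the corresponding Poincar\'e inequality. With \eqref{cov} this gives
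\begin{equation}\label{covf}
\|\Cov_{m_{s,J}}(f,\vp)\|\lesssim(1+s)^{-1}\Big(\int\|\nabla f\|^2dm_{s,J}\Big)^{1/2}.
\end{equation}
Second, since \eqref{cov} holds for every $J$, the centred logarithmic Laplace transform of $m_{s,J}$ at $v$ is at most $\gamma_s\|v\|^2/2$. By the entropy inequality, \eqref{cov} alone therefore implies
\begin{equation}\label{covent}
\|\Cov_{m_{s,J}}(f^2,\vp)\|^2\le2\gamma_s\,\Ent_{m_{s,J}}(f^2)\int f^2dm_{s,J}.
\end{equation}

\subsection{Bound on the covariance}

For $s\ge2$, Proposition~\ref{pr.known}(i) gives $\Sigma_{s,J}\le\|S_{s-1}\|_1$. As $\|G_t\|_1=1/t$, \eqref{cov} follows from Lemma~\ref{le.S}. For $s<2$ the measure is not ferromagnetic, and we need the assumption $\mu>1$. Put
\[
\epsilon_0=\tfrac14\min(1,\mu-1).
\]

\begin{lemma}\label{le.sign}
There is $t\ge1$, depending only on $\mu$, such that $\Sigma_{t+1,J}\le(t+\mu P^\perp-2\epsilon_0)^{-1}$ for all $J$, $N$ and $h\le h_0$.
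\end{lemma}

\begin{proof}
Let $K_t=tK(K+t)^{-1}$, so that $G_t=t^{-1}-t^{-2}K_t$. We claim that there are $t$ and $N_0$ such that, for $N\ge N_0$ and $\|v\|=1$,
\begin{equation}\label{claim}
\tfrac12\lp v,K_tv\rp+\tfrac12\lp|v|,K_t|v|\rp\ge\mu\|P^\perp v\|^2-\epsilon_0 .
\end{equation}
Otherwise there are counterexamples $v_n$ with $t=n$ and $N=N_n\ge n$. Then $\lp v_n,K_nv_n\rp\le2\mu$, so the discrete Fourier coefficients satisfy $\sum_{|k|>R}|\hat v_n(k)|^2\lesssim1/\min(n,R^2)$. Viewed as step functions, the $v_n$ therefore converge in $L^2(\mathbb T^d)$ along a subsequence to some $v$, and $|v_n|\to|v|$. For fixed $k$, the eigenvalue of $K_n$ with index $k$ tends to $\mu|k|^2$. By Fatou's lemma, $v\in H^1(\mathbb T^d)$ and
\[
\frac\mu{8\pi^2}\int_{\mathbb T^d}\big(|\nabla v|^2+|\nabla|v||^2\big)\le\mu\|v-\bar v\|^2-\epsilon_0 .
\]
Since $|\nabla|v||=|\nabla v|$ almost everywhere, this contradicts the Poincar\'e inequality on $\mathbb T^d$. The claim follows.

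Let $N\ge N_0$, $\|v\|=1$, and write $v=v_+-v_-$. By Proposition~\ref{pr.known}(i), the cross term $-2\lp v_+,\Sigma_{t+1,J}v_-\rp$ is nonpositive, and
\[
\lp v,\Sigma_{t+1,J}v\rp\le\lp v_+,S_tv_+\rp+\lp v_-,S_tv_-\rp\le\tfrac12\lp v,G_tv\rp+\tfrac12\lp|v|,G_t|v|\rp+Ch .
\]
By \eqref{claim}, for small $h$,
\[
\Sigma_{t+1,J}\le t^{-1}-t^{-2}(\mu P^\perp-2\epsilon_0)\le(t+\mu P^\perp-2\epsilon_0)^{-1}.
\]
For $N<N_0$ and small $h$ we have $|a|\le2\epsilon_0$. The Brascamp--Lieb inequality \cite{BL} then gives $\Sigma_{t+1,J}\le(K+t-a)^{-1}$, which suffices.
\end{proof}

\begin{proof}[Proof of \eqref{cov} for $s<2$]
With $t$ as in Lemma~\ref{le.sign}, put $A=t+\mu P^\perp-2\epsilon_0$ and $D=t+1-T_s\ge0$. Then
\[
A-D=T_s-1+\mu P^\perp-2\epsilon_0\ge2\epsilon_0 .
\]
We have $m_{s,J}\propto e^{\frac12\lp\vp,D\vp\rp}m_{t+1,J}$. Write the exponential as a Gaussian Laplace transform. This represents $m_{s,J}$ as a mixture of the measures $m_{t+1,J+D^{1/2}\zeta}$, $\zeta\in\R^\Lambda$.

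Let $\Sigma=\Sigma_{t+1,J+D^{1/2}\zeta}\le A^{-1}$. The Hessian of minus the logarithm of the mixing density is $1-D^{1/2}\Sigma D^{1/2}$, which is positive. The gradient in $\zeta$ of the conditional mean of $\lp v,\vp\rp$ is $D^{1/2}\Sigma v$. The variance decomposition and the Brascamp--Lieb inequality give
\begin{align*}
\Sigma_{s,J}&\le\E_\zeta\big[\Sigma+\Sigma D^{1/2}(1-D^{1/2}\Sigma D^{1/2})^{-1}D^{1/2}\Sigma\big]\\
&=\E_\zeta\big[(\Sigma^{-1}-D)^{-1}\big]\le(A-D)^{-1}\le(2\epsilon_0)^{-1}.\qedhere
\end{align*}
\end{proof}

\subsection{Stochastic localisation}\label{ss.loc}

Let $\Pi_s=\partial_sT_s=P^\perp+\mathbf 1_{s>2}P$, which is an orthogonal projection. Let $\vp$ have law $m_{s_0,J}$, and let $W$ be an independent standard Brownian motion in $(\R^\Lambda,\lp\cdot,\cdot\rp)$. Put
\[
Y_s=\int_{s_0}^s\Pi_r(\vp\,dr+dW_r),
\]
and write $\E_s$, $\Cov_s$, $\Ent_s$ for quantities conditioned on $(Y_r)_{r\le s}$. By Bayes' formula, the conditional law of $\vp$ is $m_{s,J+Y_s}$. The standard filtering equations (see \cite{CE,BBD}) read
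\begin{equation}\label{filter}
dY_s=\Pi_s\E_s\vp\,ds+dB_s,\qquad d\,\E_sf=\lp\Cov_s(f,\vp),dB_s\rp,
\end{equation}
where $B$ is a Gaussian martingale with covariance $\Pi_s\,ds$.

\begin{proof}[Proof of \eqref{lsi}]
We may assume that $f^2$ is bounded away from zero. By It\^o's formula and \eqref{covent},
\[
-\frac d{ds}\E\,\Ent_s(f^2)=\frac12\E\,\frac{\|\Pi_s\Cov_s(f^2,\vp)\|^2}{\E_sf^2}\le\gamma_s\,\E\,\Ent_s(f^2).
\]
Hence $\Ent_{m_{s_0,J}}(f^2)\lesssim\frac{1+s}{1+s_0}\E\,\Ent_s(f^2)$. For large $s$, the Bakry--\'Emery criterion gives $\Ent_s(f^2)\le\frac2{s-1-a}\E_s\|\nabla f\|^2$. Let $s\to\infty$ with $N$ fixed.
\end{proof}

\section{The law of the observed mean}\label{s.mean}

Let $\vp$ have law $m$, let $\mathcal N$ be an independent standard normal variable, and put
\[
\eta=\sqrt h\,(\bar\vp+\mathcal N/\sqrt2).
\]
The density of $\eta$ is the even function
\[
\varpi(\eta)=(\pi h)^{-1/2}\int e^{-(\bar\vp-\eta/\sqrt h)^2}dm .
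\]
The conditional law of $\vp$ given $\eta$ is $m_{0,J}$, with the constant field $J=2\eta/\sqrt h$. We denote it by a superscript $\eta$, and set
\[
u(\eta)=\sqrt h\,\E^\eta\bar\vp,\qquad U=-h\log\frac{\varpi}{\varpi(0)},\qquad n_f(\eta)=\big(\E^\eta\|\nabla f\|^2\big)^{1/2}.
\]
Thus $\int n_f^2\,\varpi=\cE(f)$. Differentiating, we get
\begin{equation}\label{deriv}
U'=2(\eta-u),\qquad\frac d{d\eta}\E^\eta f=\frac2{\sqrt h}\Cov^\eta(f,\bar\vp).
\end{equation}
In particular $u$ is odd and increasing, and $|u|\lesssim|\eta|$ by \eqref{cov}. Define
\[
\beta(u)=3u\big(\Tr(K-1+2P+3u^2)^{-1}-c_1\big).
\]

\begin{proposition}\label{pr.state}
For all $\eta\in\R$, with $u=u(\eta)$,
\begin{equation}\label{state}
2\eta=u+u^3+h\beta(u)+O\big(h^2(1+u^2)\big).
\end{equation}
For $|\eta|\le1$ and all $f$,
\begin{equation}\label{stein}
\big|(1+3u^2)\Cov^\eta(f,\bar\vp)-\E^\eta\overline{\nabla f}\big|\lesssim(h+\sqrt h\,|\eta|)\,n_f(\eta).
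\end{equation}
\end{proposition}

\subsection{Proof of Proposition~\ref{pr.state}}

Fix $\eta$ and work under $\E=\E^\eta$. By translation invariance, $\psi=\vp-u/\sqrt h$ is centred at every site. Put
\[
g=\sqrt h\,u,\qquad C_s=(K-1+3u^2+T_s)^{-1},\qquad D_s=-\partial_sC_s=C_s\Pi_sC_s,
\]
and write $\sigma=\sigma_s=1+u^2+s$ and $\ell=\log2\sigma$.

\medskip\noindent{\it Step 1: kernel bounds.} We claim that
\begin{equation}\label{kernels}
\begin{gathered}
\|C_s\|_1\lesssim\sigma^{-1},\qquad\|C_s\|^2\lesssim\sigma^{-1/2},\qquad|C_s(0)-c_1|\lesssim\sigma^{1/2},\\
\Big|\int\Theta[C_s]\Big|\lesssim\ell,\qquad\|\Theta[C_s]*C_s\|_1\lesssim\ell\,\sigma^{-1}.
\end{gathered}
\end{equation}
For $s\ge2$ we have $C_s=G_{s-1+3u^2}$, and this is Lemma~\ref{le.G}. For $s<2$, the operator $C_s-C_2=(2-s)P^\perp C_sC_2$ has eigenvalues $O((\nu_k+\sigma)^{-2})$. So its kernel is $O(\sigma^{-1/2})$ in $L^\infty$, and $O(\sigma^{-5/4})$ in $L^2$ and $L^1$. This gives the first line, and also $\|C_s^{\circ3}-C_2^{\circ3}\|_1\lesssim\sigma^{-1}$. The second line then follows from the case $s=2$ and the identity $C_s=C_2(1+(2-s)P^\perp C_s)$.

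\medskip\noindent{\it Step 2: the flow.} For $s\in[0,\infty]$, with $C_\infty=0$, define the polynomial
\[
b_s(z)=hz^3+3gz^2+3h(C_s(0)-c_1)z+3g(C_s(0)-C_0(0)).
\]
We let it act pointwise on fields. Expanding $\vp=\psi+u/\sqrt h$, we find that the gradient of minus the logarithm of the density of $\psi$ is $C_0^{-1}\psi+F(\psi)$, where
\begin{equation}\label{force}
F=b_\infty+hc_2b_\infty''+\kappa,\qquad\kappa=h^{-1/2}\big(u+u^3+h\beta(u)-2\eta\big).
\end{equation}
So \eqref{state} is a bound on the constant $\kappa$.

Run the localisation of Subsection~\ref{ss.loc} from $s_0=0$, with $\psi$ in place of $\vp$ in the definition of $Y$. This does not change the filtration. Put
\[
X_s=C_sY_s,\qquad M_s=\E_s\psi,\qquad F_s=\E_sF(\psi).
\]
Integration by parts under the conditional law gives $C_s^{-1}M_s+F_s=Y_s$. With \eqref{filter} we obtain
\begin{equation}\label{flow}
C_sF_s=X_s-M_s,\qquad dX_s=-D_sF_s\,ds+C_s\,dB_s .
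\end{equation}
Note that $X_0=M_0=F_0=0$. For fixed $N$, $X_s\to\psi$ in every $L^p$ as $s\to\infty$.

For a random field $Z$ let $\tn Z_p=(\E\|Z\|_p^p)^{1/p}$. Convolution with a deterministic kernel $A$ has norm at most $\|A\|_1$ for $\tn\cdot_p$, and $\Pi_s$ has norm at most $2$. We claim that for all $p<\infty$,
\begin{equation}\label{apriori}
\tn{M_s}_p+\tn{X_s}_p\lesssim\sigma^{1/4}.
\end{equation}
The centred variable $M_2(x)$ is a function of $Y_2=P^\perp(2\psi+W_2)$. By Proposition~\ref{pr.known}(i), the Lipschitz constant of this function is at most $\|S_1\|\lesssim1$. The law of $(\psi,W_2)$ satisfies a uniform logarithmic Sobolev inequality, by \eqref{lsi} and tensorisation. Herbst's argument gives $\tn{M_2}_p\lesssim1$, and Jensen's inequality extends this to $s\le2$.

On $[2,s]$, the quadratic variation of the martingale $M_r(x)$ is at most $\int_2^s\|S_{r-1}\|^2dr\lesssim s^{1/2}$. Here we used \eqref{filter}, Proposition~\ref{pr.known}(i) and Lemma~\ref{le.S}. Hence $\tn{M_s}_p\lesssim(1+s)^{1/4}$. Finally,
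\[
X_s=C_s\int_0^s\Pi_rM_r\,dr+C_sB_s .
\]
The first term has norm $\lesssim\sigma^{-1}s(1+s)^{1/4}$. The second is Gaussian with pointwise variance at most $s\|C_s\|^2\lesssim\sigma^{1/2}$. This proves \eqref{apriori}.

\medskip\noindent{\it Step 3: an approximation of $F_s$.} For $z\in\R^\Lambda$ define $\Psi_s=b_s+q_s$, where
\[
q_s(z)=-b_s'(z)\,\big(C_s*b_s(z)\big)-\tfrac12b_s''(z)\,\big(C_s^{\circ2}*b_s'(z)\big)-h\,\Theta[C_s]*b_s''(z).
\]
Then $\Psi_\infty=F-\kappa$. Let $\mathcal L=\partial_s+\frac12\sum_{x,y}D_s(x-y)\partial_{z(x)}\partial_{z(y)}$. Since $\partial_sb_s=-\frac12D_s(0)b_s''$, the operator $\mathcal L$ annihilates $b_s^{(j)}(z(x))$ for every $j$ and $x$. As $b_s'''=6h$, we can write
\[
q_s=hc_2b_s''-\sum_{j=1}^3\tau_j,\qquad\tau_j=\frac1{j!}\,b_s^{(j)}\,\big(C_s^{\circ j}*b_s^{(j-1)}\big).
\]
The product rule gives $\mathcal L\tau_j=\omega_j-\omega_{j-1}$, where $\omega_j=\frac1{j!}b_s^{(j+1)}\big((C_s^{\circ j}\cdot D_s)*b_s^{(j)}\big)$ and the dot is the pointwise product of kernels. Since $\omega_3=0$, the sum telescopes:
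\[
\mathcal L\Psi_s=\omega_0=b_s'\,D_sb_s .
\]

Let $q_s'$ and $\Psi_s'$ denote differentials in $z$. From now on all these functions are evaluated at $z=X_s$. Put $R_s=F_s-\Psi_s$. It\^o's formula and \eqref{flow} give
\begin{equation}\label{ito}
F(\psi)-\kappa=\Psi_0(0)-\int_0^\infty\Gamma_s\,ds+\int_0^\infty\Psi_s'C_s\,dB_s,
\end{equation}
where
\[
\Gamma_s=H_s+\Psi_s'D_sR_s,\qquad H_s=b_s'D_sq_s+q_s'D_s\Psi_s .
\]
For fixed $N$ the integrals converge, because $C_s=O(1/s)$ and the moments of $X_s$ are bounded. For the same reason $\mathsf R:=\sup_s\tn{R_s}_2$ is finite. Applying It\^o's formula on $[s,\infty)$ and conditioning, we also get
\begin{equation}\label{back}
R_s=\kappa-\E_s\int_s^\infty\Gamma_r\,dr,\qquad R_0=-\Psi_0(0).
\end{equation}

\medskip\noindent{\it Step 4: the remainder.} Put
\[
\ve=\ve_s=h\sigma^{-1/2}+|g|\sigma^{-3/4}\le2\sqrt h\,\sigma^{-1/4},\qquad\vartheta=h^3+h^{3/2}|u|(1+|u|).
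\]
Note that $\ve\ell\lesssim1$ and $h\le\ve\sigma^{1/2}$. By \eqref{kernels} and \eqref{apriori},
\[
\tn{b_s^{(j)}}_p\lesssim\ve\,\sigma^{(5-j)/4},\qquad j=0,1,2,3 .
\]
The differential of $q_s$ in the direction $v$ is
\begin{align*}
q_s'v={}&-b_s''v\,(C_s*b_s)-b_s'\,\big(C_s*(b_s'v)\big)-\tfrac12b_s'''v\,(C_s^{\circ2}*b_s')\\
&-\tfrac12b_s''\,\big(C_s^{\circ2}*(b_s''v)\big)-6h^2\,\Theta[C_s]*v .
\end{align*}
Apply H\"older's inequality and \eqref{kernels} term by term. For $1\le p<\tilde p<\infty$ and any random field $Z$, we obtain
\begin{equation}\label{bounds}
\begin{aligned}
\tn{C_sb_s}_p&\lesssim\ve\sigma^{1/4},&\qquad\tn{b_s'C_sZ}_p&\lesssim\ve\,\tn Z_{\tilde p},\\
\tn{C_sq_s}_p&\lesssim\ve^2\ell\,\sigma^{1/4},&\tn{q_s'C_sZ}_p&\lesssim\ve^2\ell\,\tn Z_{\tilde p}.
\end{aligned}
\end{equation}
In these expressions $\Theta[C_s]$ is always convolved with $C_s$, so \eqref{kernels} applies. Since $D_s=C_s\Pi_sC_s$, it follows that $\tn{H_s}_2\lesssim\ve^3\ell\sigma^{1/4}$. Hence
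\[
\int_0^\infty\tn{H_s}_2\,ds\lesssim\int_0^\infty\big(h^3\sigma^{-5/4}+|g|^3\sigma^{-2}\big)\ell\,ds\lesssim\vartheta .
\]

We have two bounds on $C_sR_s$. By definition, $\tn{C_sR_s}_2\lesssim\mathsf R/\sigma$. By \eqref{flow}, $C_sR_s=X_s-M_s-C_s\Psi_s$, so $\tn{C_sR_s}_4\lesssim\sigma^{1/4}$. Interpolate between them and use \eqref{bounds}:
\[
\tn{\Psi_s'D_sR_s}_2\lesssim\ve\,\tn{C_sR_s}_{32/15}\lesssim\ve\,(\mathsf R/\sigma)^{7/8}\sigma^{1/32}\lesssim\sqrt h\,\sigma^{-35/32}\,\mathsf R^{7/8}.
\]
Thus $I:=\int_0^\infty\tn{\Gamma_s}_2\,ds\lesssim\vartheta+\sqrt h\,\mathsf R^{7/8}$. Since $b_0(0)=0$,
\[
\Psi_0(0)=-9hg\,(C_0(0)-c_1)\|C_0\|^2-6hg\int\Theta[C_0]=O(\vartheta).
\]
Now \eqref{back} gives $|\kappa|\le|\Psi_0(0)|+I$ and $\mathsf R\le|\kappa|+I$. Therefore $\mathsf R\lesssim\vartheta+\sqrt h\,\mathsf R^{7/8}$. As $\mathsf R$ is finite, Young's inequality gives $\mathsf R\lesssim\vartheta+h^4\lesssim\vartheta$. We conclude that
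\begin{equation}\label{Ibound}
|\kappa|+I\lesssim\vartheta .
\end{equation}
By \eqref{force}, this proves \eqref{state}.

\medskip\noindent{\it Step 5: proof of \eqref{stein}.} Integration by parts in the direction of the constants, together with $F_0=0$, gives
\[
\E\,\overline{\nabla f}=(1+3u^2)\Cov(f,\bar\psi)+\Cov\big(f,\overline{F(\psi)}\big).
\]
Insert \eqref{ito} into the last covariance. By \eqref{Ibound} and the Poincar\'e inequality, the integral of $\Gamma_s$ contributes at most $I\sqrt{\Var f}\lesssim\vartheta\,n_f$. By \eqref{filter}, the stochastic integral contributes
\[
\int_0^\infty\E\,\big\lp1,\Psi_s'C_s\Pi_s\Cov_s(f,\psi)\big\rp\,ds .
\]
By \eqref{covf}, $\tn{\Cov_s(f,\psi)}_2\lesssim n_f/(1+s)$. So \eqref{bounds}, with $p=1$ and $\tilde p=2$, bounds this contribution by
\[
Cn_f\int_0^\infty\frac{\ve_s}{1+s}\,ds\lesssim(h+|g|)\,n_f .
\]
Since $|u|\lesssim|\eta|\le1$, we obtain \eqref{stein}.\qed

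\subsection{Laplace asymptotics}

Let $u_0=u_0(\eta)$ be the real solution of $u_0+u_0^3=2\eta$, and put
\[
U_0=\tfrac14u_0^4-\tfrac12u_0^2+(\eta-u_0)^2,\qquad U_1=\int_0^{u_0}\beta(v)\,dv .
\]
Then $U_0'=2(\eta-u_0)=u_0^3-u_0$ and $U_0''=2-4/(1+3u_0^2)$. In particular,
\[
U_0(1)=-\tfrac14,\qquad U_0''(1)=1,\qquad0\le U_0+\eta^2\lesssim\eta^4 .
\]
By \eqref{kernels}, $|\beta(u)|\lesssim|u|(1+|u|)$. The derivative $\beta'$ is locally bounded uniformly in $N$, because $\sum_k(1+\nu_k)^{-2}\lesssim1$. So on $[-3,3]$ the function $U_1$ is uniformly bounded in $C^2$, and $|U_1|\lesssim\eta^2$. The function $\beta(u)$ is the derivative of $\frac12\log\det(K-1+2P+3u^2)-\frac32c_1u^2$. Hence
\begin{equation}\label{U1}
e^{U_1(1)}=\Big(\frac{\det(K+2+2P)}{\det(K-1+2P)}\Big)^{1/2}e^{-\frac32c_1}=\sqrt2\,\pi\,p(N).
\end{equation}

\begin{proposition}\label{pr.marg}
We have
\begin{align}
U&=U_0+hU_1+O(h^2)&&\text{on }[-3,3],\label{Uexp}\\
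U(y)-U(y')&\ge c(y'-y)^2-Ch&&\text{for }0\le y\le y'\le1,\label{mono1}\\
U(y')-U(y)&\ge c(y'-y)(y'-1)-Ch&&\text{for }1\le y\le y',\label{mono2}
\end{align}
and $U(\eta)\le\eta^2$ everywhere. Moreover
\begin{equation}\label{lstar}
\lambda_*:=\frac2\pi\int e^{-\bar\vp^2}dm=2\sqrt{h/\pi}\;\varpi(0)=p(N)\,e^{-\frac1{4h}}(1+O(h)).
\end{equation}
\end{proposition}

\begin{proof}
For $|\eta|\le3$, \eqref{state} gives $u=u_0-h\beta(u_0)/(1+3u_0^2)+O(h^2)$. As $u_0'=2/(1+3u_0^2)$, \eqref{deriv} becomes $U'=U_0'+hU_1'+O(h^2)$. This proves \eqref{Uexp}.

Let $\eta\ge3$. If $u\ge2\eta/3$, then $u\ge2$, and for small $h$ \eqref{state} gives $2\eta\ge\frac45(u+u^3)\ge4u$, a contradiction. So $U'\ge2\eta/3$ on $[3,\infty)$. We also have $-U_0'\ge c\eta(1-\eta)$ on $[0,1]$ and $U_0'\ge c(\eta-1)$ on $[1,3]$. Integrating gives \eqref{mono1} and \eqref{mono2}. The bound $U\le\eta^2$ holds because $u\ge0$ for $\eta\ge0$.

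Finally, apply the one-dimensional Laplace method at $\eta=\pm1$, using \eqref{mono2} for $|\eta|\ge3$:
\[
1=\int\varpi=2\varpi(0)\sqrt{2\pi h}\;e^{\frac1{4h}-U_1(1)}(1+O(h)).
\]
With \eqref{U1} this is \eqref{lstar}.
\end{proof}

\section{Lower bound on the second spectral gap}\label{s.second}

In this section we prove Theorem~\ref{th.second}. Following \cite{BoGo,BaRo}, we define for a probability measure
\[
\Phi(v)=\sup\big\{\E[v^2w]:\ w\ge0,\ \E e^w\le9\big\}.
\]
Then $\Phi^{1/2}$ is a seminorm, and it is monotone in $|v|$. For every constant $\alpha$,
\begin{equation}\label{Phi}
\Phi(v)\le\Ent(v^2)+3\,\E v^2,\qquad\Ent(v^2)\le4\,\Phi(v-\alpha).
\end{equation}
The first bound is the entropy inequality. For the second, the choice $w=\log(1+e^2v^2/\E v^2)$ shows that $\Phi(v)\ge\Ent(v^2)+2\E v^2$. Rothaus' inequality \cite{Ro} states that $\Ent(v^2)\le\Ent((v-\E v)^2)+2\Var v$, so $\Ent(v^2)\le\Phi(v-\E v)$. Finally, $\Phi(\E v-\alpha)=(\E v-\alpha)^2\log9\le\Phi(v-\alpha)$, and the triangle inequality concludes.

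\begin{lemma}\label{le.hardy}
For $\theta\in C^1(\R)$ put $\theta^*(\eta)=\theta(\sgn\eta)$. Then, with respect to $\varpi$,
\[
\int(\theta-\theta^*)^2\varpi\lesssim h\int\theta'^2\varpi,\qquad\Phi(\theta-\theta^*)\lesssim\int\theta'^2\varpi .
\]
\end{lemma}

\begin{proof}
By symmetry we may work on $[0,\infty)$. Let $I_y=[0,y]$ for $0<y<1$, and $I_y=[y,\infty)$ for $y>1$. Muckenhoupt's form of Hardy's inequality \cite{Mu}, applied on each side of the point $1$, states that for $w\ge0$
\[
\int_0^\infty(\theta-\theta(1))^2w\varpi\le4\sup_y\Big(\int_{I_y}w\varpi\ \Big|\int_1^y\frac1\varpi\Big|\Big)\int_0^\infty\theta'^2\varpi .
\]
If $\int e^w\varpi\le9$, Jensen's inequality gives $\int_{I_y}w\varpi\le\varpi(I_y)L(y)$, where $L(y)=\log(9/\varpi(I_y))$. Put $\mathsf B(y)=\varpi(I_y)|\int_1^y\varpi^{-1}|$. It suffices to show that $\mathsf B\lesssim h$ and $\mathsf BL\lesssim1$. By Proposition~\ref{pr.marg}, $\varpi(\eta)\ge e^{-(C+\eta^2)/h}$.

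For $y<1$, \eqref{mono1} gives $\varpi(I_y)\lesssim\min(y,\sqrt h)\varpi(y)$ and $\int_y^1\varpi^{-1}\lesssim\sqrt h/\varpi(y)$. Also $L(y)\lesssim h^{-1}+\log(1/y)$.

For $y>1$, \eqref{mono2} bounds both $\varpi(I_y)/\varpi(y)$ and $\varpi(y)\int_1^y\varpi^{-1}$ by $C\min(\sqrt h,h/(y-1))\lesssim\sqrt h/y$. Also $L(y)\lesssim y^2/h$.

In both cases the two required bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.second}]
Let $\tilde f(\eta)=\E^\eta f$. By \eqref{deriv} and \eqref{covf}, $\tilde f'^2\lesssim n_f^2/h$. By \eqref{lsi}, $\Var^\eta f\lesssim n_f^2$. So under the joint law of $(\vp,\eta)$, Lemma~\ref{le.hardy} gives
\begin{equation}\label{twowell}
\E\big(f(\vp)-\tilde f(\sgn\eta)\big)^2\lesssim\cE(f).
\end{equation}
Every three-dimensional space of test functions contains some $f\neq0$ with $\tilde f(1)=\tilde f(-1)=0$. The min-max principle therefore gives $\lambda_2\ge c$.

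Now let $f\ne0$ be even, and put $\theta=(\E^\eta f^2)^{1/2}$. This is an even function of $\eta$, so $\theta^*$ is constant. By \eqref{deriv}, \eqref{covent} and \eqref{lsi}, $\theta'^2\lesssim h^{-1}\Ent^\eta(f^2)\lesssim n_f^2/h$. Using \eqref{Phi} and Lemma~\ref{le.hardy},
\[
\Ent_m(f^2)=\int\Ent^\eta(f^2)\,\varpi+\Ent_\varpi(\theta^2)\lesssim\cE(f)+\int\theta'^2\varpi\lesssim h^{-1}\cE(f).\qedhere
\]
\end{proof}

\section{Sharp spectral gap asymptotics}\label{s.gap}

By \eqref{lstar}, Theorem~\ref{th.gap} will follow once we show that $\lambda=\lambda_*(1+O(h))$.

\medskip\noindent{\bf Upper bound.}
We use the test function of \cite{DGLP},
\[
\chi(\vp)=\sqrt{2/\pi}\int_0^{\bar\vp}e^{-t^2/2}dt .
\]
It is odd, and $\cE(\chi)=\lambda_*$. Since $0\le1-\chi^2\le2e^{-\bar\vp^2/2}$, the Cauchy--Schwarz inequality gives $\Var_m\chi=1-O(\lambda_*^{1/2})$. Hence
\begin{equation}\label{upper}
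\lambda\le\cE(\chi)/\Var_m\chi\le\lambda_*(1+Ch).
\end{equation}

\noindent{\bf Lower bound.}
Let $f$ be a test function and put $\Delta=\frac12(\tilde f(1)-\tilde f(-1))$. The variable $\tilde f(\sgn\eta)$ has variance $\Delta^2$, so \eqref{twowell} gives
\begin{equation}\label{varD}
\sqrt{\Var_mf}\le|\Delta|+C\sqrt{\cE(f)} .
\end{equation}
By \eqref{deriv}, $\Delta=h^{-1/2}\int_{-1}^1\Cov^\eta(f,\bar\vp)\,d\eta$. Put $\omega(\eta)=e^{-\eta^2/h}\varpi(\eta)/\varpi(0)$. On $[-1,1]$, \eqref{Uexp} gives
\[
\omega=\exp\big(-(U_0+\eta^2)/h-U_1+O(h)\big)=1+O(h+\eta^2+\eta^4/h).
\]
We also have $(1+3u^2)^{-1}=1+O(\eta^2)$ and $\sqrt h|\eta|\le h+\eta^2$. So \eqref{stein} implies
\[
\Cov^\eta(f,\bar\vp)=\omega(\eta)\,\E^\eta\overline{\nabla f}+O(h+\eta^2+\eta^4/h)\,n_f(\eta).
\]

Consider first the error term. By \eqref{mono1}, $\varpi(\eta)\ge c\,\varpi(0)e^{c\eta^2/h}$ on $[-1,1]$. By the Cauchy--Schwarz inequality, its contribution to $\Delta$ is at most
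\[
Ch^{-1/2}\Big(\int_{-1}^1\frac{(h+\eta^2+\eta^4/h)^2}{\varpi(\eta)}\,d\eta\Big)^{1/2}\sqrt{\cE(f)}\lesssim h^{3/4}\sqrt{\frac{\cE(f)}{\varpi(0)}}\lesssim h\sqrt{\frac{\cE(f)}{\lambda_*}} .
\]
For the main term we integrate out $\eta$ before applying the Cauchy--Schwarz inequality. We have $\E[e^{-\eta^2/h}\,|\,\vp]=2^{-1/2}e^{-\bar\vp^2/2}$ and $\sqrt h\,\varpi(0)=\sqrt\pi\lambda_*/2$. So the contribution of the main term is at most
\[
\frac{\E\big[\|\nabla f\|e^{-\eta^2/h}\big]}{\sqrt h\,\varpi(0)}=\frac{\sqrt2}{\sqrt\pi\,\lambda_*}\int\|\nabla f\|e^{-\bar\vp^2/2}dm\le\sqrt{\frac{\cE(f)}{\lambda_*}} .
\]
Insert both bounds into \eqref{varD}. Since $\lambda_*^{1/2}\lesssim h$, we obtain $\Var_mf\le(1+Ch)\cE(f)/\lambda_*$. This completes the proof of Theorem~\ref{th.gap}.\qed

\section{The logarithmic Sobolev constant}\label{s.lsi}

The following criterion uses only the evenness of $m$ and its qualitative properties at fixed $N$.

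\begin{proposition}\label{pr.crit}
Let $A>0$. Suppose that $\Ent_m(f^2)\le A\,\cE(f)$ for all even $f$, that $\lambda_2\ge1/A$, and that $A\lambda\le1/432$. Then $\rho=\lambda$.
\end{proposition}

By Theorems~\ref{th.second} and \ref{th.gap}, the hypotheses hold with $A=C/h$ when $h$ is small. So the proposition implies Theorem~\ref{th.lsi}. Its proof rests on a refinement of the two-point logarithmic Sobolev inequality.

\begin{lemma}\label{le.two}
Let $\alpha,\tau\in\R$, not both zero. For the uniform measure on two points, the function $f$ with values $\alpha\pm\tau$ satisfies
\[
\Ent(f^2)\le2\tau^2-\frac{\tau^4}{6(\alpha^2+\tau^2)} .
\]
\end{lemma}

\begin{proof}
By homogeneity assume $\alpha^2+\tau^2=1$, and put $z=2\alpha\tau$. Then
\[
\Ent(f^2)=\sum_{j\ge1}\frac{z^{2j}}{2j(2j-1)},\qquad2\min(\alpha^2,\tau^2)=1-\sqrt{1-z^2}=\sum_{j\ge1}\binom{2j}j\frac{z^{2j}}{4^j(2j-1)} .
\]
Since $4^{-j}\binom{2j}j\ge\frac1{2j}$, the second series dominates the first term by term. The terms with $j=2$ differ by $z^4/24$. If $\tau^2\le1/2$, then $z^4\ge4\tau^4$ and the claim follows. If $\tau^2>1/2$, it follows from $\Ent(f^2)\le\log2$.
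\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr.crit}]
In this proof $\E$ is the expectation under $m$, and $f_e$, $f_o$ are the even and odd parts of a function $f$. By density the hypothesis extends to the form domain. By linearisation, it implies $\Var f\le\frac A2\cE(f)$ for even $f$.

Let $\phi$ be a normalised eigenfunction with eigenvalue $\lambda$. It is odd, since $\lambda<2/A$. For fixed $N$ the semigroup is hypercontractive, so $\phi$ has all moments. Testing the eigenvalue equation against truncations of $\phi^3$ gives $\E[\phi^2\|\nabla\phi\|^2]=\frac\lambda3\E\phi^4$. The Poincar\'e inequality for the even function $\phi^2$ then reads $\E\phi^4-1\le\frac23A\lambda\,\E\phi^4$. Hence $\E\phi^4\le2$.

Let $\E f^2=1$, and write $f=\alpha+\tau\phi+r$ with $r$ orthogonal to $1$ and $\phi$. Then
\[
\alpha^2+\tau^2+\E r^2=1,\qquad\cE(f)=\lambda\tau^2+\cE(r),\qquad\E r^2\le A\,\cE(r).
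\]
Consider the even functions
\[
v=(f_e^2+f_o^2)^{1/2},\qquad v_0=(\alpha^2+\tau^2\phi^2)^{1/2},\qquad v_1=(r_e^2+r_o^2)^{1/2}.
\]
Condition on the pair $\{\vp,-\vp\}$ and apply Lemma~\ref{le.two}. Since $\E v^2=1$, we have $\E[f_o^4/v^2]\ge(\E f_o^2)^2\ge\tau^4$. Therefore
\begin{equation}\label{split}
\Ent(f^2)\le2\,\E f_o^2-\tfrac16\E[f_o^4/v^2]+\Ent(v^2)\le2\tau^2+2A\,\cE(r)-\tfrac16\tau^4+\Ent(v^2).
\end{equation}

We have $|v-v_0|\le v_1$, $\E v_1^2=\E r^2$ and $\cE(v_1)\le\cE(r)$. By \eqref{Phi} and the hypotheses,
\[
\Phi(v_1)\le4A\,\cE(r),\qquad\Phi(v_0-\E v_0)\le3A\,\cE(v_0).
\]
Using \eqref{Phi} once more, together with the triangle inequality,
\begin{equation}\label{entv}
\Ent(v^2)\le4\,\Phi(v-\E v_0)\le32A\,\cE(r)+24A\,\cE(v_0).
\end{equation}

It remains to bound $\cE(v_0)$. Note that $\|\nabla v_0\|^2=\tau^4\phi^2\|\nabla\phi\|^2/(\alpha^2+\tau^2\phi^2)$. If $\alpha^2\ge1/3$, this gives $\cE(v_0)\le\lambda\tau^4\E\phi^4\le2\lambda\tau^4$. If $\alpha^2<1/3$, we use $\cE(v_0)\le\lambda\tau^2$, and either $\tau^2\ge1/3$ or $\E r^2\ge1/3>\tau^2$. In all cases
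\[
\cE(v_0)\le3\lambda\tau^4+\lambda\,\E r^2\le3\lambda\tau^4+A\lambda\,\cE(r).
\]
Insert this into \eqref{entv} and \eqref{split}. Since $72A\lambda\le1/6$, the terms in $\tau^4$ have a nonpositive sum, and
\[
\Ent(f^2)\le2\tau^2+35A\,\cE(r)\le\frac2\lambda\big(\lambda\tau^2+\cE(r)\big)=\frac2\lambda\,\cE(f).
\]
So $\rho\ge\lambda$. The reverse inequality always holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The measure $m$ is even. So by the Poincar\'e inequality, each Fourier coefficient of $\xi$ has second moment at most $h/\lambda(h,N)$, which is bounded in $N$. This gives a uniform second moment bound in $H^{-7/4}(\mathbb T^d)$, and hence tightness in $H^{-2}(\mathbb T^d)$.

For a cylinder function, the lattice gradient is the orthogonal projection of the $L^2(\mathbb T^d)$ gradient onto step functions. So the logarithmic Sobolev inequality given by Theorems~\ref{th.gap} and \ref{th.lsi} holds with the larger $L^2(\mathbb T^d)$ gradient, and it passes to weak limits. The test function $\chi$ is itself a smooth bounded cylinder function, so the bound on its Rayleigh quotient in \eqref{upper} also passes to the limit. We conclude using $\rho\le\lambda$ and the convergence of $p(N)$ noted in Section~\ref{s.basic}.
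\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BaLa} N.~Barashkov, P.~Laarne, \emph{Eyring--Kramers law for the hyperbolic $\phi^4$ model}, preprint (2024).
\bibitem{BaRo} F.~Barthe, C.~Roberto, \emph{Sobolev inequalities for probability measures on the real line}, Studia Math. 159 (2003).
\bibitem{BB} R.~Bauerschmidt, T.~Bodineau, \emph{A very simple proof of the LSI for high temperature spin systems}, J. Funct. Anal. 276 (2019).
\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau, B.~Dagallier, \emph{Stochastic dynamics and the Polchinski equation: an introduction}, Probab. Surv. 21 (2024).
\bibitem{BD} R.~Bauerschmidt, B.~Dagallier, \emph{Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures}, Comm. Pure Appl. Math. 77 (2024); arXiv:2202.02295.
\bibitem{BDW} N.~Berglund, G.~Di Ges\`u, H.~Weber, \emph{An Eyring--Kramers law for the stochastic Allen--Cahn equation in dimension two}, Electron. J. Probab. 22 (2017).
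\bibitem{BoGo} S.~Bobkov, F.~G\"otze, \emph{Exponential integrability and transportation cost related to logarithmic Sobolev inequalities}, J. Funct. Anal. 163 (1999).
\bibitem{BGK} A.~Bovier, V.~Gayrard, M.~Klein, \emph{Metastability in reversible diffusion processes II}, J. Eur. Math. Soc. 7 (2005).
\bibitem{BL} H.~Brascamp, E.~Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. 22 (1976).
\bibitem{BrDG1} M.~Brooks, G.~Di Ges\`u, \emph{Sharp tunneling estimates for a double-well model in infinite dimension}, J. Funct. Anal. 281 (2021); arXiv:1911.03187.
\bibitem{BrDG2} M.~Brooks, G.~Di Ges\`u, \emph{Eyring--Kramers asymptotics for infinite-dimensional stochastic gradient systems}, arXiv:2606.16083.
\bibitem{BFS} D.~Brydges, J.~Fr\"ohlich, A.~Sokal, \emph{A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories}, Comm. Math. Phys. 91 (1983).
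\bibitem{CE} Y.~Chen, R.~Eldan, \emph{Localization schemes: a framework for proving mixing bounds for Markov chains}, FOCS 2022.
\bibitem{DGLP} G.~Di Ges\`u, D.~Le Peutrec, \emph{Small noise spectral gap asymptotics for a large system of nonlinear diffusions}, J. Spectr. Theory 7 (2017); arXiv:1506.04434.
\bibitem{DSS} J.~Ding, J.~Song, R.~Sun, \emph{A new correlation inequality for Ising models with external fields}, Probab. Theory Related Fields 186 (2023).
\bibitem{GOVW} N.~Grunewald, F.~Otto, C.~Villani, M.~Westdickenberg, \emph{A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit}, Ann. Inst. H. Poincar\'e Probab. Statist. 45 (2009).
\bibitem{GM} M.~Gubinelli, S.-J.~Meyer, \emph{The FBSDE approach to sine-Gordon up to $6\pi$}, arXiv:2401.13648.
\bibitem{HW} M.~Hairer, H.~Weber, \emph{Large deviations for white-noise driven, nonlinear stochastic PDEs in two and three dimensions}, Ann. Fac. Sci. Toulouse Math. 24 (2015).
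\bibitem{HKN} B.~Helffer, M.~Klein, F.~Nier, \emph{Quantitative analysis of metastability in reversible diffusion processes via a Witten complex approach}, Mat. Contemp. 26 (2004).
\bibitem{MS} G.~Menz, A.~Schlichting, \emph{Poincar\'e and logarithmic Sobolev inequalities by decomposition of the energy landscape}, Ann. Probab. 42 (2014).
\bibitem{Mu} B.~Muckenhoupt, \emph{Hardy's inequality with weights}, Studia Math. 44 (1972).
\bibitem{Ro} O.~Rothaus, \emph{Analytic inequalities, isoperimetric inequalities and logarithmic Sobolev inequalities}, J. Funct. Anal. 64 (1985).
\bibitem{TW} P.~Tsatsoulis, H.~Weber, \emph{Exponential loss of memory for the 2-dimensional Allen--Cahn equation with small noise}, Probab. Theory Related Fields 177 (2020).
\end{thebibliography}

\end{document}
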